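# When does a branched surface carry a lamination?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact branched surface in an orientable 3-manifold fully carries a lamination if and only if it has a splitting with no sink sector. No essentiality hypothesis is needed. It follows that the carrying problem of Gabai and Oertel is decidable for these branched surfaces, although Mosher proved it undecidable for abstract ones. We also prove that the problem is NP-hard.

## 1. Results

Throughout, $B$ is a compact branched surface without boundary, with generic branch locus, in an orientable 3-manifold. It need not be orientable. Its fibred neighbourhood $N(B)$ has horizontal boundary $\partial_hN(B)$ and vertical boundary $\partial_vN(B)$. A lamination is *fully carried* by $B$ if it lies in $N(B)$, is transverse to the fibres, and meets every fibre.

The *branch direction* points from the two-sheeted side of the branch locus to the one-sheeted side. The *sectors* are the completed components of the complement of the branch locus. A **sink sector** is a sector, of any topological type, with nonempty boundary along all of which the branch direction points inward. A *splitting* of $B$ is a branched surface whose fibred neighbourhood is obtained by cutting $N(B)$ open along a compact surface transverse to the fibres.

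Gabai and Oertel asked when a branched surface fully carries a lamination ([GO, Problem 3.4], [G3, Problem 2.1]). We prove the following.

**Theorem A.** *$B$ fully carries a lamination if and only if some splitting of $B$ has no sink sector.*

**Theorem B.** *There is an algorithm that decides whether $B$ fully carries a lamination.*

**Theorem C.** *This decision problem is NP-hard, even for co-oriented $B$.*

### Previous results

* Mosher proved that the problem is undecidable for abstract branched surfaces, which need not embed in a 3-manifold (see [G3]). Calegari [C] recorded the embedded case as open.
* Li [Li] proved that a branched surface without sink disks fully carries an essential lamination, provided that it has no trivial bubbles, monogons or Reeb components, its complement is irreducible, and its horizontal boundary is incompressible and contains no sphere. Conversely, every essential lamination other than a lamination by planes is fully carried by such a branched surface. A variant in [Ly] assumes co-orientability, no sink disks, no carried torus, and no disk or sphere component of $\partial_hN(B)$.
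* Zannad [Z] proved that an orientable branched surface without twisted curves fully carries a lamination. This condition is not necessary.
* Agol and Li gave a procedure that halts exactly when $B$ does *not* fully carry a lamination [AL, Theorem 3.6]; this was also known to Oertel. They gave the complementary procedure when $B$ carries no sphere or torus [AL, Theorem 2.8].

Theorems A and B allow spheres, tori, compressible leaves and vanishing cycles. Theorem C shows that no polynomial-time criterion is both necessary and sufficient, unless P = NP. It also shows that there is no complete family of obstructions of polynomial size checkable in polynomial time, unless NP = coNP.

We use two ideas from [Li]: pushing holonomy along the branch direction into cycles, and enlarging a safe region by splitting. Conjugating interval maps by infinite repetition is also classical; see [G2].

There are two main new steps. First, we resolve all the cycles simultaneously, without any essentiality assumption, using one self-similar automorphism of $\mathbb Q$ (§3). Second, we show how to replace an arbitrary lamination by one along which the required splitting exists (§4). Replacement is unavoidable: if a branched surface has nonempty branch locus and no sink sector, every lamination that it fully carries has nontrivial holonomy.

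### Results used

Besides Reeb stability and standard facts about surfaces and branch equations, the proof of Theorem A uses two results about an essential lamination $Z$ in a closed orientable 3-manifold.

* **(E1)** [GO, Theorem 1] An efficient transverse arc with endpoints in $Z$ cannot be homotoped, relative to its endpoints, into a leaf. In particular this applies when the complementary regions are products and the arc crosses each one it enters from one side to the other.
* **(E2)** (Gabai [G1]; see also [Li, Theorem 1] and [KR, Theorem 8.13].) If all leaves of $Z$ are planes, the manifold is the 3-torus.

## 2. Ordered surfaces

Sums of linearly ordered sets are concatenations, products are lexicographic, and automorphisms preserve order. A *gap* is a pair of consecutive points, regarded as the cut between them. We write $C$ for the middle-thirds Cantor set. Every Cantor subset of $\mathbb R$ is order-isomorphic to $C$.

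Each point of $B$ has a model neighbourhood $D_1\cup\dots\cup D_k$, made of $k\le3$ smooth disks stacked in this order for a local co-orientation. Here $k=2$ on a branch arc and $k=3$ at a double point.

An **ordered surface** over an open subset of $B$ is a surface mapping to that subset, with a linear order on each fibre. The order is reversed when the local co-orientation is reversed. Over each small model neighbourhood we require it to have the form
$$\bigsqcup_{i=1}^k D_i\times X_i ,$$
where the $X_i$ are nonempty ordered sets with the discrete topology, and the fibres are ordered as subsets of $X_1+\dots+X_k$.

Its components, possibly uncountably many, are its *leaves*. Each leaf meets each fibre in a countable set. An ordered surface is *Cantor* if all its fibres are order-isomorphic to $C$.

We use the following operations.

* We may *restrict* to any union of leaves that meets all fibres.
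* We may *blow up* leaves: replace each by a covering space with nonempty ordered fibres, and order the result lexicographically. For a co-oriented leaf $L$, a blow-up is specified by an action of $\pi_1L$ on an ordered set.
* In particular we may *double* a leaf, replacing it by its two-sheeted cover of sides. The resulting leaves are co-orientable, hence orientable.

**Lemma 2.1.** *The following are equivalent:*

1. *$B$ fully carries a lamination;*
2. *there is an ordered surface over $B$;*
3. *there is a Cantor ordered surface over $B$.*

*Moreover, every ordered surface whose fibres are order-isomorphic to compact subsets of $\mathbb R$ is realized by a fully carried lamination.*

*Proof.* A fully carried lamination, with its leaf topology, is an ordered surface. For the last statement, realize the ordered surface in $N(B)$ over each model neighbourhood, and average the heights of its points along the fibres by a partition of unity. Convex combinations of increasing embeddings are increasing embeddings, so the result is a lamination.

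It remains to show that (2) implies (3). An operation on ordered sets can be applied fibrewise if it is natural for isomorphisms and reversals and commutes with finite sums.

Let $X^*$ consist of the pairs $(A,-)$ with $A$ a nonempty initial segment of $X$, and $(A,+)$ with $A$ a proper, possibly empty, initial segment. Order these by inclusion and then by $-<+$. Then $(X+Y)^*=X^*+Y^*$, and $X^*$ has both endpoints. Apply this operation and restrict to the finitely many leaves through the endpoints of the fibres. Now all fibres are countable and have both endpoints.

Let $C_0\subset C$ consist of $0$, $1$ and the endpoints of the gaps. Replace each fibre $X$ by the Dedekind completion of $X\times C_0$. This commutes with finite sums of orders that have endpoints. In the order topology the result is compact, metrizable, perfect and totally disconnected, so it is isomorphic to $C$. ∎

## 3. Constructing a lamination

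### 3.1. Two lemmas

A *type* is an isomorphism class of pairs $(Y,h)$, where $Y$ is an ordered set isomorphic to $\mathbb Q$ and $h$ is an automorphism of $Y$. Types can be summed over any nonempty countable linear order. Put
$$O=(\mathbb Q,\mathrm{id}),\qquad T_\pm=(\mathbb Q,\ y\mapsto y\pm1).$$
Any sum of copies of $O$ is $O$. If some orbit of $h$ is unbounded in both directions, the type is $T_+$ or $T_-$, as one sees by matching fundamental intervals.

A *word* $W$ is a nonempty countable linear order whose elements are labelled $O$, $T_+$, $T_-$ or $*$. We write $W(Y)$ for the corresponding sum with $Y$ substituted for $*$.

**Lemma 3.1.** *Given words $W_1,\dots,W_m$, there is a type $U$ such that:*

* (a) *$U$ is unchanged by reversing the order, and by replacing the automorphism with any nonzero power;*
* (b) *$U+W_j(U)+U=U$ for every $j$;*
* (c) *every countable sum of copies of $O$ and $U$ that begins and ends with $O$ and contains a $U$ equals $O+U+O$.*

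*Proof.* Let $Y$ be a countable ordered set with an automorphism, possibly empty. Put $V_0(Y)=O$. Let $V_1(Y),\dots,V_{4m}(Y)$ be the $W_j(Y)$, with the order kept or reversed and the automorphism kept or inverted. Choose a colouring $\kappa:\mathbb Q\to\{0,\dots,4m\}$ in which every colour is dense, and set
$$\Phi(Y)=\sum_{r\in\mathbb Q}V_{\kappa(r)}(Y).$$
An equivariant inclusion $Y\subset Y'$ induces $\Phi(Y)\subset\Phi(Y')$, and $\Phi$ commutes with increasing unions. Hence $U=\bigcup_n\Phi^n(\emptyset)$ satisfies $U=\Phi(U)$. It is a countable sum of copies of $O$ and $T_\pm$. So it is a type, and it is isomorphic to its positive powers.

Cantor's back-and-forth argument gives the following fact.

> $(\ast)$ A sum of the $V_i(U)$ over a countable dense order without endpoints, in which every index $i$ occurs densely, equals $U$.

Reversal and inversion permute the $V_i(U)$, so $(\ast)$ gives (a). Expanding the two outer copies of $U$ as $\Phi(U)$ gives (b).

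For (c), merge each maximal run of $O$'s into one $O$, and set aside the first and last. Each remaining $O$ has a $U$ somewhere on each side, and any two are separated by a $U$. After expanding every $U$, we can apply $(\ast)$. ∎

A simple closed curve in a surface is *essential* if it bounds no disk. Let $\mathbb Z^{\mathbb Z}\rtimes\mathbb Z$ be the group of maps $(n,t)\mapsto(n+a,\,t+k_n)$ of $\mathbb Z\times\mathbb Z$. Its subgroup $\mathbb Z^{\mathbb Z}$ is defined by $a=0$.

**Lemma 3.2.** *Let $c_1,\dots,c_r$ be disjoint essential simple closed curves in a connected orientable surface $L$ without boundary. There is a homomorphism $\rho:\pi_1L\to\mathbb Z^{\mathbb Z}\rtimes\mathbb Z$ sending every $c_i$ to a nonzero element of $\mathbb Z^{\mathbb Z}$.*

*Proof.* Only finitely many compact subsurfaces $R$ are bounded by a single $c_i$. Each has positive genus, so it contains a nonseparating curve disjoint from all the $c_j$. A generic integer combination of the intersection numbers with these curves is a class $a\in H^1(L;\mathbb Z)$ that vanishes on every $c_j$ and is nonzero on every $R$.

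Let $\tilde L$ be the associated $\mathbb Z$-cover, possibly disconnected, and choose lifts $\tilde c_i$. We claim that each is nonzero in $H_1(\tilde L)$. This is clear if $c_i$ is nonseparating. Otherwise, every component of the preimage of either side of $c_i$ is noncompact, so $\tilde c_i$ bounds no compact subsurface.

Since $H_1(\tilde L)$ is free abelian, some class in $H^1(\tilde L;\mathbb Z)$ is nonzero on all the $\tilde c_i$. Take the corresponding $\mathbb Z$-cover of $\tilde L$. The monodromy of the composite cover of $L$ is the required $\rho$. ∎

### 3.2. The construction

**Proposition 3.3.** *If $B$ has no sink sector, it fully carries a lamination.*

*Proof.* We may discard components of $B$ that are closed surfaces. Call a path *outward* if it crosses the branch locus only transversely, away from double points, and in the branch direction. In an ordered surface, transport along an outward path embeds the entire initial fibre as an interval of the final fibre.

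**Step 1: push the obstruction into cycles.** Choose an outward-pointing boundary arc for each sector. Following these exits leads from every sector into a cycle. We obtain disjoint embedded outward closed curves $\gamma_1,\dots,\gamma_s$, each crossing the branch locus, such that every sector is joined to one of them by an embedded outward arc.

Each $\gamma_i$ is the core of a thin smooth annulus or Möbius band in $B$. In the second case, replace $\gamma_i$ by the boundary of the band. Now every $\gamma_i$ has a left and a right side. Transport around it preserves the co-orientation, because the ambient manifold is orientable.

Triangulate $B$ with the branch locus in the 1-skeleton. There is a Cantor ordered surface over $B$ minus the centres of the triangles. To build it, take all $X_i=C$ near the vertices, extend along the edges using $C+C\cong C$, and extend radially.

Add one puncture $x_i$ on each $\gamma_i$. Given any other puncture $z$, choose an embedded outward arc from $z$ to some $x_i$, avoiding the remaining punctures. Cut the ordered surface along all lifts of the arc that start next to $z$, and reglue so as to cancel the monodromy around $z$. The regluing is an automorphism of an interval in each fibre, so the result is an ordered surface. It extends over $z$. Repeating this, we leave only the punctures $x_i$.

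**Step 2: the equation at a cycle.** Fix $\gamma=\gamma_i$ and $x=x_i$. Let $X$ be the fibre at a base point just before $x$ on $\gamma$. Let $f,g:X\to X$ be transport around the left and right push-offs of $\gamma$. They differ by precomposition with the monodromy around $x$. So they have the same image $X'$, which is a proper interval of $X$.

Identify the fibre just after $x$ with $X$ in two ways, by passing to the left and to the right of $x$. Cut along all lifts of $\gamma\setminus\{x\}$ that start in this fibre. Reglue the left side to the right side by an automorphism $v$ of $X$, using these two identifications. Back at the base point, the new gluing is $gvf^{-1}$ on $X'$ and the identity elsewhere. Hence the monodromy around $x$ becomes trivial if
$$v=\mathrm{id}\ \text{ on }X\setminus X',\qquad vf=gv. \tag{1}$$

Let $K_f=\bigcap_nf^n(X)$ and $K_g=\bigcap_ng^n(X)$. These *cores* are intervals on which $f$ and $g$ act as automorphisms. The formula
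$$v(f^ny)=g^ny\qquad(y\in X\setminus X',\ n\ge0)$$
is an isomorphism from the part of $X$ below $K_f$ to the part below $K_g$, and likewise above. So (1) has a solution whenever
$$(K_f,f)\cong(K_g,g). \tag{2}$$

This reasoning remains valid after restriction and blow-up. We use those operations to arrange (2) for all cycles at once.

**Step 3: distinguished curves.** Fixed points of $f$ correspond to closed lifts of the left push-off. Call a fixed point *essential* if its lift is essential in its leaf. By Reeb stability, every inessential fixed point has a neighbourhood consisting of inessential fixed points. So the essential fixed points form a compact set.

This set is nonempty. Indeed, some endpoint of $X$ lies outside $X'$, and its iterates converge to a fixed point that is a limit of non-fixed points.

Let $p$ and $q$ be the least and greatest essential fixed points. A non-fixed point of $K_f$ lies between the two limits of its orbit, and both limits are essential. Therefore:

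> Every point of $K_f$ outside $[p,q]$ is an inessential fixed point.

Call the lifts through $p$ and $q$ *distinguished*. Do the same for $g$, and for every cycle.

Restrict to finitely many leaves that meet all fibres and contain the distinguished curves. Then double every leaf, and replace each $p$ by its lower copy and each $q$ by its upper copy. The displayed property persists. Now the fibres are countable, the leaves are co-orientable, and $p<q$. The distinguished curves form a finite family of disjoint essential simple closed curves.

**Step 4: blow up.** Let $U=(Y,u)$ be a type satisfying (a) of Lemma 3.1, to be specified below. Replace each leaf that contains no distinguished curve by its product with $\mathbb Q$.

For each other leaf $L$, take $\rho$ from Lemma 3.2, applied to the distinguished curves in $L$. Let $\pi_1L$ act through $\rho$ on
$$\mathbb Q+(\mathbb Z\times Y)+\mathbb Q,$$
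trivially on the outer summands and by $(n,y)\mapsto(n+a,u^{k_n}y)$ on the middle one. Blow up $L$ using this action.

Each new core is the preimage of the old one. The old core is partitioned into fixed points and convex hulls of nontrivial orbits. Over each such hull, the new type is $T_\pm$. Over a fixed point it is, by (a), one of
$$O,\qquad O+T_\pm+O,\qquad O+\sum_{n\in\mathbb Z}A_n+O\quad(A_n\in\{O,U\}).$$
Which expression occurs does not depend on the choice of $U$. Inessential fixed points give $O$. The points $p$ and $q$ give the third expression, with at least one $A_n=U$.

For each core, let $W$ be the word describing the part strictly between $p$ and $q$, with an $O$ added at each end. Choose $U$ by applying Lemma 3.1 to these $2s$ words. By (c), the type over each $p$ and each $q$ is $O+U+O$. By (b), every core has type
$$O+U+W(U)+U+O=O+U+O .$$

Thus (2) holds for every cycle. The regluings of Step 2 take place over disjoint curves, so we can perform them all and fill in the punctures. Lemma 2.1 now gives a fully carried lamination. ∎

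A lamination fully carried by a splitting of $B$ is fully carried by $B$. This proves the "if" part of Theorem A.

## 4. Constructing a splitting

Triangulate $B$ with the branch locus in the 1-skeleton, and let $\lambda$ be a fully carried lamination. Its leaves are tiled by *plaques*, the lifts of the triangles. Let $\Omega_\sigma$ be the compact ordered set of plaques over a triangle $\sigma$, and put $\Omega=\bigsqcup_\sigma\Omega_\sigma$. A *block* is a nonempty clopen interval in some $\Omega_\sigma$.

Crossing an edge of $\sigma$ either carries $\Omega_\sigma$ monotonically onto a block, or divides it at a gap into two blocks and does this for each.

A *minimal set* is a minimal nonempty closed union of leaves. Call it *exceptional* if it is not a compact leaf. An exceptional minimal set has no plaque that is isolated in it.

### 4.1. Finiteness

The next lemma is a version of the Kneser–Haken counting argument.

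**Lemma 4.1.** *The lamination $\lambda$ has finitely many exceptional minimal sets. If it is the closure of finitely many leaves, it has finitely many minimal sets.*

*Proof.* Mark the extreme plaques of each $\Omega_\sigma$, and the two plaques at each gap where an edge divides $\Omega_\sigma$. For the second statement, also mark one plaque in each of the given leaves. If there are $m$ marks, at most $m$ minimal sets contain a mark.

Take distinct unmarked minimal sets $Z_1,\dots,Z_k$, and let $E\subset\Omega$ consist of their plaques and the marks. Each mark has at most two immediate neighbours in $E$. So all but at most $2m$ of the $Z_i$ contain no neighbour of a mark. Let $Z$ be one of these.

Suppose $y\in Z$ and $y'$ are neighbours in $E$. The closed interval between them contains no mark, so it crosses every edge undivided. Its image has no plaque of any $Z_i$ in its interior. By the choice of $Z$, it has no mark there either. Thus $y$ and $y'$ are carried to neighbours in $E$.

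The set of such pairs with $y'\notin Z$ is nonempty. It is also finite, since $Z$ and $E\setminus Z$ are disjoint compact sets of plaques. It is preserved by crossing edges, so $Z$ is a compact leaf. This proves that there are at most $3m$ exceptional minimal sets.

Each plaque of the compact leaf $Z$ has a neighbour in $E$ on both sides. The open intervals between these two neighbours form a nonempty open union of leaves containing no mark. This is impossible if the marked leaves are dense. In that case there are at most $3m$ minimal sets. ∎

### 4.2. Removing minimal sets of planes

**Lemma 4.2.** *Let $S$ be a compact connected surface containing a two-sided nonseparating simple closed curve. Consider the $I$-bundle over $S$ with orientable total space. Suppose that over $\partial S$ we are given a transverse lamination meeting each fibre in a Cantor set that contains the endpoints. Then it extends to such a lamination over $S$, in which the closure of every leaf meets the horizontal boundary.*

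*Proof.* Cut $S$ along the curve, obtaining boundary circles $b_1,b_2$. Let $\Pi$ be a regular neighbourhood of these circles and an arc joining them. It is a pair of pants. The rest of the cut surface has free fundamental group, with a basis that includes loops around all the circles of $\partial S$. So the lamination extends over the rest, with some holonomy $\varphi\in\mathrm{Aut}(C)$ along the third boundary circle of $\Pi$.

Choose an increasing sequence of gaps $(\alpha_n)_{n\in\mathbb Z}$, converging to the two ends of $C$, with $\varphi(\alpha_{n+1})>\alpha_n$. Choose $\psi\in\mathrm{Aut}(C)$ with $\psi(\alpha_n)=\alpha_{n+2}$. Both $\psi$ and $\varphi\psi$ move every point other than the endpoints upward. Extend the lamination over $\Pi$ with these holonomies along $b_1$ and $b_2$, oriented in parallel.

Any two automorphisms that move all non-endpoints upward are conjugate: match the fundamental blocks between a gap and its image. Each is also conjugate to the inverse of the other by an order-reversing map. Since the total space is orientable, the gluing of $b_1$ to $b_2$ reverses their directions exactly when it reverses the fibre. In either case the lamination can be glued.

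Every leaf passes over $b_1$, where it lies in the horizontal boundary or spirals toward it. ∎

**Proposition 4.3.** *If $B$ fully carries a lamination, it fully carries a Cantor lamination in which no minimal set consists entirely of planes.*

*Proof.* Start with a Cantor lamination $\lambda$, and let $Z$ be a minimal set of planes. By Lemma 4.1, it suffices to remove $Z$ without creating a new exceptional minimal set.

Each leaf of $Z$ is isolated in $Z$ from at most one side, and only countably many leaves have such a side. Replace each of these leaves $L$ by $L\times C$, identifying $L$ with the end copy on the side where $Z$ accumulates. The lamination remains Cantor. The added leaves accumulate on $Z$, so there is no new minimal set. Now the plaques of $\lambda$ in each closed gap of $Z$ form a Cantor set.

**Step 1: put $Z$ in the 3-torus.** Over each triangle met by $Z$, take the region between its lowest and highest plaques. After rounding corners, the union is a fibred neighbourhood $N_0\subset N(B)$ that fully carries $Z$ and has $\partial_hN_0\subset Z$.

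Cutting $N_0$ along $Z$ gives an $I$-bundle over a possibly disconnected surface with compact boundary. Each horizontal boundary component of this bundle is a closed subset of a plane and has compact boundary. So it is either compact or a plane minus finitely many open disks. Consequently, the components of the base without boundary are planes. The remaining components are finite in number and have finitely many ends, all annular.

Split $N_0$ along compact cores of the latter components, taking the whole component when it is compact. What remains of these components is a union of bundles $S^1\times[0,\infty)\times I$. Call the resulting fibred neighbourhood $N_Z$.

Each boundary circle of $\partial_hN_Z$ bounds a properly embedded half-open annulus in its leaf, on the side away from $\partial_hN_Z$. The leaves are planes, so every component of $\partial_hN_Z$ is a disk. Thus each component of $\partial N_Z$ consists of two horizontal disks and a vertical annulus.

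Fill each of these spheres with $D^2\times I$. We obtain a closed orientable manifold $M'$ on which the fibres extend to a line field. The completed complementary regions of $Z$ in $M'$ are copies of $\mathbb R^2\times I$. So $Z$ is an essential lamination by planes, and $M'$ is the 3-torus by (E2).

**Step 2: find a closed surface.** Triangulate the branched surface underlying $N_Z$. By (E1), a leaf in the universal cover of $M'$ meets each lifted fibre of $N_Z$ at most once. Since $\pi_1M'=\mathbb Z^3$, a ball of radius $r$ in a leaf has $O(r^3)$ plaques.

Hence there is a sequence of balls in which the proportion of boundary plaques tends to zero. A limit of their normalized plaque counts is a nonnegative solution of the branch equations. This solution is positive: by minimality, every plaque is within bounded leafwise distance of a plaque over any given triangle.

The equations have integer coefficients, so they have an integer solution with all weights at least $2$. It gives a closed surface $\Sigma$ fully carried by $N_Z$, which we may take to contain $\partial_hN_Z$.

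No component of $\Sigma$ is a sphere or a projective plane. Otherwise the preimage of $\Sigma$ in $\mathbb R^3$ would contain an embedded sphere transverse to a nowhere-zero vector field, contradicting the Poincaré–Hopf theorem.

**Step 3: replace $Z$.** Cutting $M'$ along $\Sigma$ gives $I$-bundles over closed surfaces. By Step 2, none of these surfaces is a sphere or a projective plane. Cutting $N_Z$ along $\Sigma$ gives the same bundles with finitely many disks removed from their bases. Each base therefore contains a two-sided nonseparating curve.

Return to $N_Z\subset N(B)$. The vertical boundary of these bundles is $\partial_vN_Z$, where $\lambda$ provides the boundary data of Lemma 4.2. Keep $\lambda$ outside $N_Z$, and fill the bundles using that lemma.

The result is a Cantor lamination fully carried by $B$. Every leaf that meets $N_Z$ has a compact leaf of $\Sigma$ in its closure. All other leaves are leaves of $\lambda$. So $Z$ has disappeared, and no exceptional minimal set has been created. ∎

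### 4.3. Drains

A **drain** is a sequence of pairwise disjoint blocks $J_0,\dots,J_{n-1}$, each with a chosen *exit edge*, with the following property. Crossing the exit edge carries $J_i$ onto $J_{i+1}$ for $i<n-1$, and carries $J_{n-1}$ onto a *proper* subset of $J_0$.

**Proposition 4.4.** *If $B$ fully carries a lamination, it fully carries one with $\Omega$ totally disconnected and with finitely many disjoint drains, such that every leaf either meets a drain or is an isolated compact leaf.*

*Proof.* Take the lamination of Proposition 4.3, and let $\lambda$ be the closure of finitely many of its leaves that together meet all sectors. By Lemma 4.1, $\lambda$ has finitely many minimal sets.

In each minimal set $Z$ choose a leaf, not simply connected if $Z$ is exceptional, and double it. Each resulting leaf $L$ has the newly created gap on one side. Call the other side *up*.

The group $\pi_1L$ is generated by conjugates of simple cycles in the dual graph of the tiling by plaques. Let $c$ be such a cycle, based at a plaque $p$, with holonomy $h$. Suppose $\lambda$ accumulates on $L$ from above. For a gap $\alpha$ of $\lambda$ above $p$ and sufficiently close to it, the block $[p,\alpha)$ can be transported around $c$ in either direction. Its images at the distinct plaques of $c$ are pairwise disjoint. We distinguish two cases.

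*Case 1: $Z$ is a compact leaf.* Consider each of the one or two new leaves $L$ that is not isolated. Its holonomy on the upper side is nontrivial, since otherwise Reeb stability would give infinitely many compact leaves. So there are a simple cycle $c$ and gaps $\alpha$ arbitrarily close to $p$ with $h(\alpha)\ne\alpha$. Orient $c$ so that $h(\alpha)<\alpha$. Then $J_0=[p,\alpha)$ generates a drain.

*Case 2: $Z$ is exceptional.* Choose a new leaf $L$ on which $Z$ accumulates from above. It is noncompact and not simply connected, so $\pi_1L$ is a nontrivial free group. Choose a homomorphism $e:\pi_1L\to\mathbb Z$ and a simple cycle $c$ with $e(c)\neq0$.

Blow up $L$ using the action $u^{e(\cdot)}$ on $C$, where $u$ moves some points up and others down. Choose $\alpha$ as above, and orient $c$ so that $h(\alpha)\le\alpha$. The copy of $C$ inserted at $p$ contains a gap $\beta$ with $h(\beta)>\beta$. The block between $\beta$ and $\alpha$ generates a drain.

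There are finitely many cycles, and they lie in distinct new leaves. Choosing all the gaps $\alpha$ close enough makes the drains disjoint. The fibres of the blow-up are compact, metrizable and totally disconnected, so Lemma 2.1 realizes it as a lamination.

Every leaf of the blow-up covers a leaf $\ell$ of $\lambda$. If $\ell$ is compact, Case 1 shows that the covering leaf is isolated or meets a drain.

If $\ell$ is noncompact, its closure contains a minimal set $Z$. When $Z$ is compact, $\ell$ accumulates from above on the base plaque $p$ of one of its drains. When $Z$ is exceptional, the open interval between $p$ and $\alpha$ meets $Z$, so it meets $\ell$. Either way, $\ell$ has a plaque whose entire preimage lies in a drain. Every leaf covering $\ell$ therefore meets that drain. ∎

### 4.4. End of the proof of Theorem A

Take the lamination of Proposition 4.4. Its construction gives only finitely many isolated compact leaves. Let $A_0\subset\Omega$ be the union of the drains and the plaques of those isolated compact leaves that miss the drains. Regard each of the latter plaques as a block.

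Let $A_{n+1}$ consist of $A_n$ and all plaques adjacent to $A_n$ across an edge. The sets $A_n$ are clopen and cover $\Omega$. By compactness, $A_n=\Omega$ for some $n$.

Partition each $A_{n+1}\setminus A_n$, inductively, into finitely many blocks so small that crossing some edge carries each of them into a single block of $A_n$. We obtain a finite partition of $\Omega$ into blocks. Apart from the blocks of the isolated compact leaves above, each block has an exit edge carrying it into another block, and following exits eventually leads around a drain.

The gaps of the lamination have a mid-surface $G\subset N(B)$. It is transverse to the fibres, is triangulated by the gaps of $\Omega$, and has as its boundary the core circles of $\partial_vN(B)$. Let $\Gamma\subset G$ be the finite subcomplex consisting of $\partial G$ and the closed triangles given by the gaps between consecutive blocks.

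Let $F$ be a thin regular neighbourhood of $\Gamma$ in $G$, with frontier in general position. Choose it so that, in each triangle not in $\Gamma$, the part outside $F$ is convex and contains the centre and the midpoints of the edges not in $\Gamma$. Split $B$ along $F$ to obtain $B'$.

The points of $B'$ over the centre of a triangle $\sigma$ correspond to the blocks $J\subset\Omega_\sigma$. Call them $x_J$. We make three observations.

1. Along a segment toward the centre of a triangle, sheets of $F$ may end, but none begins. So every sector of $B'$ is joined to some $x_J$ by an outward path.

2. Suppose the exit edge carries $J$ into $J'$. A gap inside $J$ continues across that edge to a gap inside $J'$, so the corresponding edge of $G$ is not in $\Gamma$. Hence the path from centre to centre through the midpoint of the exit edge lifts to an outward path from $x_J$ to $x_{J'}$. If $J$ is carried onto a proper subset of $J'$, this path crosses the branch locus of $B'$.

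3. An isolated compact leaf whose plaques are blocks gives a component of $B'$ that is a closed surface.

Thus, from every sector of $B'$ that is not a closed surface, some outward path crosses the branch locus. At its first crossing, the branch direction points out of that sector. So $B'$ has no sink sector. ∎

## 5. Proof of Theorem B

The input is a triangulated description of $N(B)$ with linear fibres. Run the following two procedures in parallel.

The first enumerates the compact rational PL surfaces in $N(B)$ that are transverse to the fibres and in general position. For each, it constructs the split branched surface and checks its sectors. Every splitting occurs up to isotopy. By Theorem A, this procedure finds a splitting with no sink sector exactly when $B$ fully carries a lamination.

The second is the procedure of [AL, Theorem 3.6], which halts exactly when $B$ does not fully carry a lamination. Such a procedure also follows from Lemma 2.1. An ordered surface consists of a nonempty order for each triangle and gluing isomorphisms for the edges, subject to closing conditions at the vertices. These are the models of one first-order sentence computable from $B$. By Gödel's completeness theorem, if there is no model, a search through proofs finds a contradiction.

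Exactly one procedure halts. ∎

The algorithm also handles compact branched surfaces with boundary, by doubling. Applied to the finitely many sub-branched surfaces, it decides whether $B$ carries any nonempty lamination, fully or not. The proof gives no explicit bound on the running time.

## 6. Proof of Theorem C

We reduce from 3-SAT. We may assume that every variable occurs with both signs.

**An orientation problem.** Make a graph with a node for each variable and each clause. Each occurrence of a variable in a clause gives a *wire* joining the two nodes. Divide the wire ends at each node into *groups*. At a clause, each end is its own group. At a variable, the positive occurrences form one group and the negative occurrences another.

Call an orientation of the wires *good* if, at every node, all the wires of some group point inward. The formula is satisfiable exactly when a good orientation exists. Given a satisfying assignment, point a wire toward its clause exactly when its literal is true. Conversely, given a good orientation, set each variable so that the literals in a chosen inward group are false.

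**The branched surface.** For each node take $D\times I$, with $D$ an oriented disk. A *slit* is an arc in $\partial D\times\operatorname{int}I$ transverse to the fibres. At each slit, cut $D\times I$ open along a narrow strip extending radially inward from the arc. Choose the strips in general position.

To a group of $k$ wire ends allot a rectangle $[0,5k+5]\times[0,k+1]$ in $\partial D\times\operatorname{int}I$. Its first coordinate follows the orientation of $\partial D$, and different rectangles lie over disjoint arcs. In this rectangle make the slits
$$a_i=[0,5i-1]\times\{i\}\quad(1\le i\le k+1),\qquad b_i=[5i+1,5k+5]\times\{i\}\quad(0\le i\le k).$$
Extend $b_k$ forward, and extend the slit $a_1'$ of the cyclically next group backward, until they overlap with $a_1'$ above $b_k$.

Write $s<t$ when the slit $t$ passes above the slit $s$. The complete list of these relations is
$$a_i<a_j,\quad b_i<b_j,\quad b_i<a_j\qquad(i<j\text{ within a group}),\qquad\text{and}\qquad b_k<a_1'. \tag{3}$$

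The $i$th wire end of the group has the *window* $[5i-2,5i+2]\times[i-1,i+1]$. This window lies between $b_{i-1}$ and $a_{i+1}$ and contains the tips of $a_i$ and $b_i$.

Glue the two windows of each wire by a map that reflects the first coordinate and preserves the vertical direction. This exchanges the $a$ and $b$ tips. Finally, double along what remains of the sides $\partial D\times I$.

The result is an orientable manifold that is the fibred neighbourhood of a co-oriented branched surface $B$ without boundary. It can be constructed in polynomial time. By Lemma 2.1, it suffices to show that there is an ordered surface over $B$ exactly when there is a good orientation.

**From an ordered surface to an orientation.** Over the central part of each disk $D$, the ordered surface is a product, with some fibre $X$. Each slit determines a cut of $X$, and these cuts satisfy (3).

At a window, the gluing identifies two intervals of the respective fibres and exchanges the $a$ and $b$ cuts. So $b_i<a_i$ holds at no more than one end of each wire. Point the wire toward that end, or arbitrarily if there is none.

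Suppose that at some node every group had a wire with $a_i\le b_i$. Then
$$a_1\le a_i\le b_i\le b_k<a_1'$$
for every group. Going around the disk gives a contradiction. So the orientation is good.

**From a good orientation to an ordered surface.** Add to (3) the relation $b_i<a_i$ at the head of each wire, and $a_i<b_i$ at its tail. Within one group there is no cycle of relations, as one sees by ordering the slits by height. So any cycle would have to pass through every group of a node, from $a_1$ to $b_k$.

In a group whose wires all point inward, the relations are compatible with
$$b_0<\dots<b_k<a_1<\dots<a_{k+1}.$$
No chain in that group leads from $a_1$ to $b_k$. Hence there is no cycle, and the relations at each node extend to a linear order on its slits.

Choose distinct irrational cuts of $\mathbb Q$ in this order. Take the product with fibre $\mathbb Q$ over the centre of $D$, and divide it at the slits according to these cuts. At each window, the two tips divide the fibre into three copies of $\mathbb Q$. The tips occur in matching order at the two ends of the wire, so the pieces can be glued. Doubling gives an ordered surface over $B$. ∎
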